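\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entire solutions in the plane]{Entire solutions of $u_{11}u_{22}=1$ and J\"orgens' theorem for elliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire solutions of $u_{11}u_{22}=1$ in $\R^2$, with no assumption on growth. They are given by explicit integrals against positive measures on the circle. This solves a problem of Mooney and Savin, and gives a Liouville theorem with the optimal rate and constant. The main step applies to general elliptic equations $F(D^2u)=0$ in the plane: if a non-quadratic entire solution is semiconvex in $k\ge 2$ directions, then its Hessian is a branched covering of degree $d$ with $(k-1)d\le 2$. In particular convex entire solutions are quadratic, without uniform ellipticity or concavity of the equation.
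\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper concerns entire solutions of fully nonlinear elliptic equations in two variables, and in particular of
\begin{equation}\label{Eq}
u_{11}u_{22}=1,\qquad u_{11}>0 .
\end{equation}
Mooney and Savin \cite{MS} proposed (\ref{Eq}) as a model for concave equations with non-convex solutions, such as the complex Monge-Amp\`ere equation. It is invariant under
\begin{equation}\label{Inv}
u\mapsto u(\lambda x_1,\lambda^{-1}x_2)+b\,x_1x_2,\qquad \lambda>0,\quad b\in\R .
\end{equation}
They proved that viscosity solutions are smooth and that entire solutions of quadratic growth are quadratic polynomials. They also found the entire solution
\begin{equation}\label{MSsol}
f(x_1)f(x_2),\qquad ff''=1,\quad f(0)=1,\quad f'(0)=0 .
\end{equation}
Thus J\"orgens' theorem \cite{J}, that entire solutions of $\det D^2u=1$ in $\R^2$ are quadratic, has no direct analogue for (\ref{Eq}). The first open problem in \cite{MS} is to classify the entire solutions.

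We solve this problem, and we explain the difference between the two equations. It lies in the number of directions in which solutions are convex.

Let $\mathcal S$ be the space of symmetric $2\times 2$ matrices. By an \emph{elliptic equation} we mean a smooth connected surface $\Gamma\subset\mathcal S$ without boundary, closed as a subset of $\mathcal S$, that has a positive definite normal at each point. An example is a component of $\{F=0\}$, where $F$ is smooth on $\mathcal S$ and $(F_{ij})>0$ on that component. The ellipticity may degenerate in any way at infinity. A \emph{solution} is a smooth function with $D^2u\in\Gamma$. We call $u$ \emph{semiconvex in the direction $e$} if $u_{ee}$ is bounded below, and we regard $\pm e$ as one direction.

\begin{thm}\label{Degree}
Let $u$ be a non-quadratic entire solution of an elliptic equation $\Gamma$. Assume that $u$ is semiconvex in $k\ge 2$ distinct directions. Then $D^2u:\R^2\to\Gamma$ is a proper branched covering, and its degree $d$ satisfies
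$$(k-1)\,d\le 2 .$$
Each of the cases $(k,d)=(2,1),\,(2,2),\,(3,1)$ occurs.
\end{thm}

\begin{cor}\label{Jorgens}
An entire solution of an elliptic equation in $\R^2$ that is semiconvex in four directions is a quadratic polynomial. In particular, convex entire solutions are quadratic polynomials.
\end{cor}

\noindent When the Hessian is bounded, this follows from Nirenberg's estimates \cite{N}. Rigidity without such a bound is known, in any dimension, for particular operators. See Calabi \cite{C} and Pogorelov \cite{P} for the Monge-Amp\`ere equation, Chang--Yuan \cite{CY} and Shankar--Yuan \cite{SY} for convex and semiconvex solutions of $\sigma_2(D^2u)=1$, and Zhou--Zhu \cite{ZZ} for convex solutions of $k$-Hessian equations. Warren's examples \cite{Wa} show that $\sigma_2(D^2u)=1$ has other entire solutions. For the complex Monge-Amp\`ere equation, Chu and Liu \cite{CL} proved rigidity under two-sided quadratic bounds. We know of no earlier result for general equations in the plane.

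Our second result is the classification for (\ref{Eq}). Write $z=s+it$. We identify an angle $\alpha$ with the point $e^{i\alpha}$ of the unit circle, and we put $\xi+i\eta=e^{-i\alpha}z$. Let
$$E(r)=\int_0^r e^{-\sigma^2/2}\,d\sigma,\qquad M(r)=\int_0^\infty e^{r\sigma-\sigma^2/2}\,d\sigma,\qquad \ell=M(0)=\sqrt{\pi/2}.$$
We use two families of maps from $\C$ to $\R^2$, extended by continuity where a denominator vanishes:
\begin{align*}
K_\alpha(z)&=\left(\frac{e^{-t^2/2}M(\xi)-\ell-E(t)\sin\alpha}{\cos\alpha},\ \frac{e^{-s^2/2}M(\xi)-\ell-E(s)\cos\alpha}{\sin\alpha}\right),\\
P_\alpha(z)&=\left(\frac{e^{\xi\cos\alpha}-1}{\cos\alpha},\ \frac{e^{\eta\sin\alpha}-1}{\sin\alpha}\right).
\end{align*}
We say that a finite positive measure $\nu$ on the circle \emph{reaches} a closed coordinate quadrant or half-plane $Q$ if
$$\int\frac{d\nu(\alpha)}{\dist(e^{i\alpha},Q)}=\infty .$$
Here and below $1/0=\infty$, so this holds in particular when $\nu(Q)>0$.

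\begin{thm}\label{Class}
Up to translations, the addition of affine functions and the transformations (\ref{Inv}), the non-quadratic entire solutions of (\ref{Eq}) are exactly those given by
$$(\log u_{22}+iu_{12})(X(z))=H(z),\qquad z\in\C,$$
with $H$ and $X$ in the following list. Here $c\in\R$, and $\nu,m$ are finite positive measures.
\begin{enumerate}
\item[(A)] $H=z^2/2$ and
$$X=c\,(E(t),-E(s))+\int K_\alpha\,d\nu(\alpha),$$
where $\nu$ reaches all four quadrants.
\item[(B)] $H=z$ and $X=\int P_\alpha\,dm(\alpha)$, where $m$ is concentrated on a half-open half circle and reaches at least three quadrants.
\item[(C)] $H=z$ and
\begin{equation}\label{Rep1}
X=c\,P_\theta+\int_{[\theta-\pi,\theta)}\frac{P_\alpha-\cos(\theta-\alpha)P_\theta}{\sin(\theta-\alpha)}\,d\nu(\alpha),
\end{equation}
where $\int d\nu/\sin(\theta-\alpha)=\infty$ and $\nu+\delta_\theta+\delta_{\theta-\pi}$ reaches at least three quadrants.
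\end{enumerate}
In each case $X$ is a diffeomorphism of $\C$ onto $\R^2$, and the parameters are uniquely determined by $H$ and $u$.
\end{thm}

\begin{rem}\label{Examples}
The solution (\ref{MSsol}) is case (A) with $c=0$ and $\nu$ the uniform probability measure. Case (C) with $\theta=c=0$ and $\nu=\delta_{-\pi}$ is the solution
$$u(-te^s,\ s-t^2/2)=e^s(1+t^4/3),$$
which grows exponentially.
\end{rem}

Finally, we find the slowest possible growth of a non-quadratic solution.

\begin{thm}\label{Liouville}
If $u$ is an entire solution of (\ref{Eq}) and
$$\liminf_{R\to\infty}\frac{\sup_{B_R}u}{R^2\log R}<1,$$
then $u$ is a quadratic polynomial. For the solution (\ref{MSsol}) the quotient tends to $1$.
\end{thm}

The proofs use the hodograph method (see e.g.\ \cite{Be}, \cite{KP}): as a function of the Hessian, the position $x$ solves a linear system. Adding a bounded solution of this system to $x$ does not change its topological degree. Bounded solutions come from solutions of the nonlinear equation in polygons, and convexity in two or three directions allows us to construct them. This is in the spirit of the comparison with Scherk's surface by Finn and Osserman \cite{FO}. For (\ref{Eq}), the polygon solution is the solution in a square from \cite[Remark 4.1]{MS}. The same degree argument shows that a certain derivative of $x$ is positive, and Widder's theorem \cite{Wi} then produces the measures.

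Sections \ref{Hodograph}--\ref{DegreeSection} contain the proof of Theorem \ref{Degree}. Theorem \ref{Class} is proved in Sections \ref{Two} and \ref{One}, and Theorem \ref{Liouville} in Section \ref{LiouvilleSection}. We close with some questions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hodograph System}\label{Hodograph}

Identify $\R^2$ with $\C$. For $A\in\mathcal S$ let
$$\tau=\tfrac12(A_{11}+A_{22}),\qquad \zeta=\tfrac12(A_{11}-A_{22})-iA_{12}.$$
Then $Ae=\tau e+\bar\zeta\bar e$, the eigenvalues of $A$ are $\tau\pm|\zeta|$, and $Ae\cdot e=\tau+\re(\zeta e^2)$ for unit vectors $e$. Ellipticity means that $|d\tau|<|d\zeta|$ on $\Gamma$. Hence $\zeta:\Gamma\to\C$ is a local diffeomorphism, and lifts of segments stay bounded. Since $\Gamma$ is closed and connected, $\zeta$ is a covering map, and therefore
\begin{equation}\label{Graph}
\Gamma=\{\tau=h(\zeta)\},\qquad h\in C^\infty(\C),\quad |\nabla h|<1 .
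\end{equation}
Conversely, every such graph is an elliptic equation.

We make $\Gamma$ a Riemann surface using the metric $-\det dA=|d\zeta|^2-d\tau^2$ and the orientation given by $\zeta$. Let $N(A)$ be the positive definite normal to $\Gamma$ at $A$ with determinant one. Let $\R^2_A$ be the plane with the complex structure for which $N(A)^{-1/2}:\R^2_A\to\C$ is complex linear. These structures are compatible with linear changes of $x$ of determinant one, and with translations of $\Gamma$.

Let $S$ be a Riemann surface and $A:S\to\Gamma$ a holomorphic map. We call a smooth map $X=(X_1,X_2):S\to\R^2$ \emph{conformal over $A$} if $dX:T_zS\to\R^2_{A(z)}$ is complex linear for every $z$. This is a linear elliptic system. Its solutions form a real vector space that contains the constants.

\begin{lem}\label{Basic}
\begin{enumerate}
\item[(a)] If $u$ solves $\Gamma$ in a domain, then $D^2u$ is holomorphic for the complex structure $\R^2_{D^2u(x)}$ on that domain.
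\item[(b)] If $X$ is conformal over $A$ and is a diffeomorphism onto a simply connected domain, then $A\circ X^{-1}$ is the Hessian of a solution.
\item[(c)] A non-constant conformal map on a connected surface is open and discrete. Its local degree is positive, and equals one exactly where $dX\neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
A field $A(x)\in\Gamma$ is locally a Hessian if and only if $A\,dx$ is closed, that is, $\partial_{\bar x}\zeta=\partial_x\tau$. At a given point we can change variables so that $N=I$. Then $d\tau=0$ there, and the condition becomes the Cauchy-Riemann equation. This proves (a) and (b).

For (c), note that in a local coordinate $\psi=N^{-1/2}(X-X(z_0))$ solves an equation $\psi_{\bar z}=a\psi+b\bar\psi$ with smooth coefficients. By Carleman's similarity principle \cite{V}, $\psi$ is locally a holomorphic function times a continuous function without zeros. So either $X$ is constant, or $\psi=c(z-z_0)^j+o(|z-z_0|^j)$ with $c\ne0$ and $j\geq1$.
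\end{proof}

For an entire solution $u$, let $\Sigma$ denote $\R^2$ with the complex structure in (a). The identity map of $\Sigma$ is conformal over $D^2u$. The following lemma is the only place where we compare $u$ with other solutions.

\begin{lem}\label{Count}
Let $\pi:S\to\Sigma$ be a proper holomorphic map of degree $j$, where $S$ may be disconnected. Let $Y$ be bounded and conformal over $D^2u\circ\pi$. Then $\pi+Y$ is proper and takes every value exactly $j$ times, counted with local degree. If $Y$ is non-constant on each component of $S$, then $Y$ takes every value at most $j$ times.
\end{lem}

\begin{proof}
The maps $\pi+\lambda Y$, $0\le\lambda\le1$, form a proper homotopy, and local degrees are positive. This gives the first claim. It follows that $\epsilon\pi+Y$ takes every value $j$ times, for each $\epsilon>0$. If $Y$ took some value at $j+1$ points, then for small $\epsilon$ the map $\epsilon\pi+Y$ would take that value near each of them.
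\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solutions in Polygons}\label{Polygons}

In this section we construct bounded conformal maps. We use standard facts about quasiconformal maps, for which we refer to \cite{AIM}.

\begin{prop}\label{Bounded}
Assume that $Ae\cdot e$ is bounded below on $\Gamma$ for each $e$ in a set of directions.
\begin{enumerate}
\item[(a)] If these are the three directions of the sides of a triangle $T$, there is a map $G:\Gamma\to\R^2$, conformal over the identity, with $\overline{G(\Gamma)}=\overline T$.
\item[(b)] If there are two directions, there are a double cover $\tilde\Gamma\to\Gamma$ branched over one point and a bounded non-constant map $G:\tilde\Gamma\to\R^2$ that is conformal over it.
\end{enumerate}
\end{prop}

\begin{proof}
After a linear change of variables, $T$ is equilateral in case (a), and the directions are the coordinate axes in case (b). Denote the directions by unit vectors $e_j$, and let
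$$\gamma(\zeta)=\max_j\left(-\re(\zeta e_j^2)\right)\ge0 .$$
After adding a multiple of $I$ to $\Gamma$ we have $h\ge\gamma+2$. The cover $\tilde\Gamma$ will be branched over $\zeta=0$.

\smallskip
{\bf Truncation:} Let $b_n=n-\frac12\sqrt{1+|\zeta|^2}$. Fix a smooth convex function $\chi$ with $\chi(r)=|r|$ for $|r|\ge1$, and set
$$h_n=\tfrac12\left(h+b_n-\chi(h-b_n)\right).$$
Then $|\nabla h_n|<1$, so the graph $\Gamma_n$ of $h_n$ is an elliptic equation. On any compact set, $h_n=h$ for large $n$. We have $h_n=b_n$ where $b_n\le\gamma+1$, and $h_n>\gamma$ elsewhere. Hence $D_n=\{h_n>\gamma\}=\{b_n>\gamma\}$ is a bounded convex neighborhood of $0$.

The boundary of $D_n$ is a union of arcs, one for each $j$. The $j$th arc lies in a sector centered at the direction $-\bar e_j^2$, and $Ae_j\cdot e_j=0$ over it. In case (a), let $S_n$ be the part of $\Gamma_n$ over $D_n$. When $e_j$ turns by $2\pi/3$, so does $-\bar e_j^2$ modulo $2\pi$. Thus the three arcs have the same cyclic order as the corresponding sides of $T$. In case (b), let $S_n$ be the double cover of that part branched over $0$. It has four boundary arcs, on which $A_{11}$ and $A_{22}$ vanish alternately. In both cases let $A_n:\overline{S_n}\to\Gamma_n$ be the natural map.

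\smallskip
{\bf Mapping onto a polygon:} We claim that there is a homeomorphism $G_n:\overline{S_n}\to\overline{\Pi_n}$ that is a diffeomorphism in the interior, is conformal over $A_n$, and sends each arc where $Ae_j\cdot e_j=0$ to a side parallel to $e_j$. Here $\Pi_n=T$ in case (a), and $\Pi_n$ is a rectangle in case (b). This is a form of the Riemann mapping theorem for elliptic systems (compare \cite{Bo}), and we recall the argument.

In case (a), identify $\overline{S_n}$ conformally with $\overline T$, so that the arcs become the corresponding sides. Given a continuous map $f:\overline T\to\overline T$, equip $T$ with the complex structure $\R^2_{A_n(f(x))}$. Its dilatation is at most some $K$ independent of $f$. Let $\Phi f:\overline T\to\overline T$ be the $K$-quasiconformal map that fixes the vertices and is conformal from this structure to the standard one. Such normalized maps form a compact family and depend continuously on the Beltrami coefficient. By Schauder's theorem $\Phi$ has a fixed point $f$.

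In case (b), let $\mathcal R_\rho=[0,\rho]\times[0,1]$, and identify $\overline{S_n}$ conformally with some $\mathcal R_{\rho_0}$, respecting the sides. The unknown is now a pair $(f,\rho)$ with $f:\mathcal R_\rho\to\mathcal R_{\rho_0}$ continuous and $\rho_0/K\le\rho\le K\rho_0$. (We view $f$ as a function on $\mathcal R_1$ by a horizontal stretch.) With the structure defined by $f$, the rectangle $\mathcal R_\rho$ is conformal to some $\mathcal R_{\rho_1}$, where $\rho/K\le\rho_1\le K\rho$. Let $\hat f$ be this conformal map followed by the stretch onto $\mathcal R_{\rho_0}$, and put $\Phi(f,\rho)=(\hat f,\rho\rho_0/\rho_1)$. Again there is a fixed point, and at a fixed point $\rho_1=\rho_0$.

In both cases $f$ is H\"older continuous in the interior, hence so is its Beltrami coefficient. By Schauder theory $f$ is a smooth diffeomorphism there. We take $G_n=f^{-1}$.

\smallskip
{\bf Uniform bound:} By Lemma \ref{Basic}(b), $A_n\circ G_n^{-1}=D^2w_n$ for a solution $w_n\in C^2(\overline{\Pi_n})$ of $\Gamma_n$. The function $w_n$ is affine on each side. The difference of two solutions of $\tau=h_n(\zeta)$ solves a linear elliptic equation without lower order terms, so it obeys the maximum principle. Below, $n$ is large and $C$ does not depend on $n$.

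In case (a), subtract an affine function so that $w_n=0$ on $\partial T$. Comparison with $h(0)|x|^2/2$ gives $|w_n|\le C$.

In case (b), multiply $G_n$ by a constant so that the longer side has length one. By symmetry we may assume that $\Pi_n=(0,1)\times(0,\epsilon)$ with $\epsilon\le1$. Let $y$ be the image of the branch point, and let $v$ be $w_n$ minus its second order Taylor polynomial at $y$. Then $D^2v=D^2w_n-h(0)I$ vanishes to order exactly two at $y$. So the expansion of $v$ at $y$ starts with a quartic that is harmonic in suitable linear coordinates. Near $y$ there are four sectors where $v<0$, separated by sectors where $v>0$. By the maximum principle and the Jordan curve theorem, the four sectors lie in distinct components of $\{v<0\}\cap\overline{\Pi_n}$, and each of these components meets the boundary.

On each side $v$ is a concave quadratic with second derivative $-h(0)$. Hence each of the four components contains a corner, and therefore exactly one corner. In particular, on each side $v$ is negative at the ends and non-negative somewhere. This gives $|v|\le C\epsilon^2$ on the short sides, so
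\begin{equation}\label{Bdry}
\left|v-\tfrac12h(0)\,x_1(1-x_1)\right|\le C\epsilon^2\quad\text{on }\partial\Pi_n .
\end{equation}
Thus $|v|\le C$, and $|w_n|\le C$ after subtracting an affine function.

We also need a lower bound for $\epsilon$. Let $A^*\in\Gamma$ be the point with $\zeta=-1$, and let $\delta=h(0)-A^*_{11}=h(0)-h(-1)+1$. Then $0<\delta<h(0)$. The polynomial
$$v^*=\tfrac12(A^*-h(0)I)x\cdot x+\tfrac12\delta x_1$$
equals $\frac12\delta x_1(1-x_1)+O(\epsilon)$ in $\Pi_n$, and $v-v^*$ is a difference of two solutions. By (\ref{Bdry}),
$$v\ge\tfrac12\delta x_1(1-x_1)-C\epsilon\quad\text{in }\Pi_n .$$
The set $\{v\le0\}$ joins all four corners to $y$, so it meets the line $x_1=1/2$. Hence $\epsilon\ge\delta/(8C)$.

\smallskip
{\bf Limit:} Along a subsequence, $\Pi_n$ converges to a non-degenerate polygon $\Pi$. On any compact subset of $\Gamma$, respectively $\tilde\Gamma$, the maps $G_n$ are uniformly bounded and solve a fixed linear elliptic system for large $n$. So a subsequence converges locally smoothly to a conformal map $G$ with values in $\overline\Pi$.

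Let $B\subset\subset\Pi$ be a ball of radius $r$. Touching $w_n$ from above by a paraboloid, we find $x_n\in B$ with $D^2w_n(x_n)\le Cr^{-2}I$. At this point $\tau+|\zeta|\le Cr^{-2}$ and $\tau\ge\gamma\ge0$. Therefore the points $G_n^{-1}(x_n)$ stay in a compact set, and the image of $G$ meets $\overline B$. We conclude that the image of $G$ is dense in $\Pi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Degree of the Hessian}\label{DegreeSection}

\begin{proof}[{\bf Proof of Theorem \ref{Degree}:}]
Let $\zeta(x)$ be the $\zeta$-coordinate of $D^2u(x)$. By Lemma \ref{Basic}(a) this map is open and discrete, and it is quasiregular on $\zeta^{-1}(B)$ for every disc $B\subset\C$.

\smallskip
{\bf The image is dense:} Suppose that $\zeta$ omits a neighborhood of $\zeta_0$. Choose $B=B_R(\zeta_0)$ that meets the image. By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $\chi$ of $\C$ such that $\zeta\circ\chi^{-1}$ is holomorphic on $\chi(\zeta^{-1}(B))$. Then $\log^+(R/|\zeta\circ\chi^{-1}-\zeta_0|)$ is a non-constant bounded subharmonic function on $\C$, which is impossible.

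So $D^2u(\R^2)$ is dense in $\Gamma$. In particular $Ae\cdot e$ is bounded below on $\Gamma$ for each of the $k$ directions, and Proposition \ref{Bounded} applies.

\smallskip
{\bf Two directions:} Take $G$ and $\tilde\Gamma$ from part (b). Let $\kappa$ be a global holomorphic coordinate on $\Gamma$ that vanishes at the branch value. Let $S\to\Sigma$ be the two-sheeted Riemann surface of $\sqrt{\kappa\circ D^2u}$. The Hessian lifts to a holomorphic map $\tilde A:S\to\tilde\Gamma$. By Lemma \ref{Count}, $G\circ\tilde A$ takes every value at most twice, and hence so does $\tilde A$. Thus $D^2u$ takes every value other than the branch value at most twice. Since $D^2u$ is holomorphic, it takes every value at most twice, counted with multiplicity.

\smallskip
{\bf Three directions:} Take $G$ from part (a). By Lemma \ref{Count} with $j=1$, the map $G\circ D^2u$ is injective. Hence $D^2u$ is injective.

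\smallskip
{\bf Four directions:} Take maps $G,G^*$ from part (a) for triangles $T,T^*$ with different triples of directions. Put $Y=G\circ D^2u$ and $Y^*=G^*\circ D^2u$. At each point $dY$, $dY^*$ and the identity lie in the space of complex linear maps of $\R^2_{D^2u(x)}$, which has real dimension two. If $dY$ and $dY^*$ were independent at some point, then $x+\lambda Y+\lambda^*Y^*$ would have a critical point for some real $\lambda,\lambda^*$. Its local degree there would be at least two, contrary to Lemma \ref{Count}.

Therefore $dY^*=\lambda(x)\,dY$ in a ball where $dY$ is invertible. Since $d\lambda\wedge dY=0$, the function $\lambda$ is constant. Then $G^*-\lambda G$ is constant on an open set, hence on $\Gamma$. So $T^*$ is homothetic to $T$, a contradiction. Thus $k\le3$.

\smallskip
{\bf Properness:} Fix $R>0$. Since $\zeta$ takes every value at most twice and is quasiregular on $\zeta^{-1}(B_{2R})$, it has finite Dirichlet integral on that set. Hence there are radii $r_j\uparrow\infty$ such that the length of the part of the curve $\zeta(\partial B_{r_j})$ in $B_{2R}$ tends to zero. If infinitely many of these curves met $B_R$, their diameters would tend to zero. As $\zeta$ is open, $\zeta(B_{r_j})$ lies in the convex hull of the curve, so $\zeta$ would be constant.

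Thus the curves miss $B_R$ for large $j$. All points of $B_R$ then have the same number of preimages in $B_{r_j}$, counted with multiplicity. This number is non-decreasing in $j$ and at most two, so it is eventually constant. Hence $\zeta^{-1}(B_R)$ is bounded. We conclude that $D^2u$ is a proper holomorphic map of degree $d$, with $(k-1)d\le2$.

\smallskip
{\bf Examples:} The solutions in Remark \ref{Examples} have $(k,d)=(2,2)$ and $(2,1)$. For the last case, parametrize $\R^2$ by
$$x=y_1e_1+y_2e_2+y_3e_3,\qquad y_i>0,\quad y_1y_2y_3=1,$$
where $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(-1,-1)$. Let
$$u=\sum_{i=1}^3\left(\frac1{2y_i^2}+6y_i\log y_i-5y_i\right).$$
Using $\sum dy_i/y_i=0$, one finds that
\begin{align*}
u_{e_1}&=y_1(y_2^2+y_3^2)-y_2y_3(y_2+y_3)+6\log y_1,\\
u_{e_1e_1}&=y_2^2+y_3^2+4y_2y_3,
\end{align*}
and cyclically. So $u$ is convex in three directions and $D^2u$ is a proper map. Under a variation $dy_i=\theta_iy_i$ with $\sum\theta_i=0$ we have
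$$\det(dD^2u)=-2(y_1y_2+y_2y_3+y_3y_1)^2(\theta_1^2+\theta_2^2+\theta_3^2).$$
Thus $D^2u$ is a proper immersion along which $|d\tau|<|d\zeta|$. The covering argument that gave (\ref{Graph}) shows that it is a diffeomorphism onto an elliptic equation.
\end{proof}

Corollary \ref{Jorgens} is the case $k=4$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solutions of Degree Two}\label{Two}

From now on $\Gamma$ is the equation (\ref{Eq}). Put $q=\log A_{22}$ and $p=A_{12}$. Then $-\det dA=dq^2+dp^2$, and $H=q+ip$ is a conformal map of $\Gamma$ onto $\C$. Since $N=\operatorname{diag}(e^q,e^{-q})$, a map $X(z)$ is conformal over a holomorphic function $H(z)$ if and only if
\begin{equation}\label{System}
e^{-q/2}\,dX_1+ie^{q/2}\,dX_2=X'\,dz
\end{equation}
for some complex function $X'$. We take (\ref{System}) as the definition of $X'$.

Let $u$ be a non-quadratic entire solution. By Theorem \ref{Degree}, $H:\Sigma\to\C$ is proper of degree one or two. There is no proper holomorphic map from the disc to $\C$, so $\Sigma$ is conformal to $\C$ and $H$ is a polynomial. The transformations (\ref{Inv}) add an arbitrary constant to $H$. We may therefore assume that $H=z$ or $H=z^2/2$, and after a translation that $x=0$ at $z=0$. Together with Lemma \ref{Basic}(b), this reduces Theorem \ref{Class} to the following problem: \emph{for these two functions $H$, find all solutions of (\ref{System}) with $X(0)=0$ that are diffeomorphisms of $\C$ onto $\R^2$.}

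We need two tools. The first is Widder's theorem (\cite{Wi}; see \cite{LZ} for several variables): a non-negative solution of $U_\tau+\frac12\Delta U=0$ on $\R^2\times(0,\infty)$ has the form
\begin{equation}\label{Widder}
U(z,\tau)=\int_{\R^2}e^{z\cdot y-\tau|y|^2/2}\,d\mu(y)
\end{equation}
for a unique positive measure $\mu$.

The second is a version of the Noshiro-Warschawski univalence criterion, combined with a standard argument for monotone operators \cite{Mi}, \cite{HS}. Write $a\wedge b=a_1b_2-a_2b_1$. Two solutions $G,X$ of (\ref{System}) satisfy
\begin{equation}\label{Wedge}
\dot G\wedge\dot X=\im(\overline{G'}X')\,|\dot z|^2
\end{equation}
along any curve $z(\cdot)$.

\begin{lem}\label{Monotone}
Let $G,X$ solve (\ref{System}) in $\C$ and vanish at $0$. Assume that $G$ is a diffeomorphism onto a convex domain $\Omega$ and that $\im(\overline{G'}X')>0$. Regard $X$ as a function of $g=G(z)\in\Omega$.
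\begin{enumerate}
\item[(a)] We have $(g-\hat g)\wedge(X(g)-X(\hat g))>0$ for $g\ne\hat g$. In particular $X$ is a diffeomorphism onto its image.
\item[(b)] If $X$ is not onto, then one of the following holds. Either there is $g^*\in\partial\Omega$ such that $e\wedge X$ is bounded above on each segment in $\Omega$ that ends at $g^*$, where $e$ is the direction of motion toward $g^*$. Or $\Omega$ contains a ray with direction $e$, and $e\wedge X$ is bounded above on all of $\Omega$.
\item[(c)] If $g^*\in\partial\Omega$ and $g^*\wedge X$ is bounded on the segment from $0$ to $g^*$, then $X$ is not onto.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by integrating (\ref{Wedge}) along a segment in $\Omega$.

For (b), let $x^*$ be an omitted value, and exhaust $\Omega$ by compact convex sets $\Omega_j$. By Brouwer's theorem there is $g_j\in\Omega_j$ with $(g-g_j)\wedge(X(g_j)-x^*)\ge0$ for all $g\in\Omega_j$. If the $g_j$ accumulated at a point of $\Omega$, then $X$ would equal $x^*$ there. So along a subsequence either $g_j\to g^*\in\partial\Omega$, or $|g_j|\to\infty$ and $g_j/|g_j|\to e$. By (a),
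$$(g-g_j)\wedge(X(g)-x^*)\ge0\quad\text{for } g\in\Omega_j,$$
and the two alternatives follow in the limit.

For (c), apply (a) with $g$ on the segment and $\hat g$ in a small ball around $0$. We get $\hat g\wedge X(g)\le g\wedge X(g)+C$. Hence $X$ is bounded on the segment, so it is not a homeomorphism onto $\R^2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Class} in degree two:}]
Let $H=z^2/2$, so $q=(s^2-t^2)/2$. Write $X'=e^{-|z|^2/4}(W+iV)$ with $W,V$ real. Then (\ref{System}) reads
\begin{equation}\label{System2}
\nabla X_1=e^{-t^2/2}(W,-V),\qquad \nabla X_2=e^{-s^2/2}(V,W).
\end{equation}
The bounded map
\begin{equation}\label{Box}
G=(E(t),-E(s)),\qquad G'=-ie^{-|z|^2/4},
\end{equation}
is a solution, and is a diffeomorphism onto the square $\Omega=(-\ell,\ell)^2$. Using $M'(r)=1+rM(r)$, one checks that $K_\alpha$ is a solution with $K_\alpha(0)=0$, $W=M'(\xi)$ and $V=\eta M(\xi)$.

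\smallskip
{\bf Representation:} Suppose that $X$ is a diffeomorphism onto $\R^2$. By Lemma \ref{Count}, $X+\lambda G$ has no critical point for any real $\lambda$. So $X'/G'$ is never real, which means that $W\neq0$. Exactly one of the two choices of coordinate $\pm z$ gives $W>0$, and we make that choice.

The compatibility conditions for (\ref{System2}) are
\begin{equation}\label{Compat}
V_s=tW-W_t,\qquad V_t=W_s-sW .
\end{equation}
They imply $\Delta W=z\cdot\nabla W+2W$. Hence $U=\tau^{-1}W(z/\sqrt\tau)$ is a positive solution of $U_\tau+\frac12\Delta U=0$. By uniqueness, its measure $\mu$ in (\ref{Widder}) is homogeneous of degree two. So $d\mu=r\,dr\,d\nu(\alpha)$ in polar coordinates, and
$$W=\int M'(\xi)\,d\nu(\alpha)$$
for a unique finite measure $\nu$. The solution $X-\int K_\alpha\,d\nu$ has $W=0$. By (\ref{Compat}) its $V$ is constant, so it equals $cG$. This is the formula in (A).

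\smallskip
{\bf Surjectivity:} Now let $X$ be given by that formula, with any $c$ and any $\nu\neq0$. Then $\im(\overline{G'}X')=e^{-|z|^2/2}W>0$, so Lemma \ref{Monotone} applies. By the symmetries of the square, it is enough to examine one corner and one side of $\Omega$.

The segment from $0$ to the corner $(\ell,-\ell)$ is the ray $s=t\ge0$. On it $(1,-1)\wedge X=X_1+X_2$, which has derivative $2e^{-s^2/2}W$ in $s$. For $a<1$, integration of
$$a\,\frac{d}{ds}\left(e^{-s^2/2}M(as)\right)=e^{-s^2/2}\left((a^2-1)M'(as)+1\right)$$
gives $\int_0^\infty e^{-s^2/2}M'(as)\,ds=\ell/(1-a)$. By monotonicity in $a$, the integral is infinite for $a\ge1$. Therefore
$$\lim_{s\to\infty}(X_1+X_2)(s,s)=2\ell\int\frac{d\nu(\alpha)}{(1-\cos\alpha-\sin\alpha)_+}.$$
The denominator is comparable to the distance from $e^{i\alpha}$ to the first quadrant. If $\nu$ does not reach this quadrant, then $X$ is not onto by Lemma \ref{Monotone}(c). If it does, then this corner is not a point $g^*$ as in Lemma \ref{Monotone}(b).

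A point inside the side $g_2=-\ell$ is approached with $t$ fixed and $s\to\infty$. Here $e\wedge X=X_1$, and since $M(-\infty)=0$,
$$X_1(\infty,t)-X_1(0,t)=e^{-t^2/2}\int\frac{M(t\sin\alpha)}{(-\cos\alpha)_+}\,d\nu(\alpha).$$
This is also infinite if $\nu$ reaches the first quadrant. We conclude that $X$ is onto if and only if $\nu$ reaches all four quadrants.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solutions of Degree One}\label{One}

Let $H=z$, so $q=s$. The system (\ref{System}) implies
\begin{equation}\label{Dirac}
\Delta X_1=\partial_sX_1,\qquad \partial_{\bar z}X'=\tfrac14\overline{X'},\qquad \Delta X'=\tfrac14X' .
\end{equation}
The maps $P_\alpha$ are solutions, with $P_{\alpha+\pi}=-P_\alpha$ and
$$P_\alpha'=e^{-i\alpha}\varphi_\alpha,\qquad \varphi_\alpha=e^{(s\cos2\alpha+t\sin2\alpha)/2}.$$
Note that $e^{s/2}\varphi_\alpha=e^{\xi\cos\alpha}$ and $e^{-s/2}\varphi_\alpha=e^{\eta\sin\alpha}$.

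To obtain positivity in this case, we use the map (\ref{Box}) on double covers of the $z$-plane and send the branch point to infinity.

\begin{lem}\label{HalfPlane}
If $X$ solves (\ref{System}) with $H=z$ and is a diffeomorphism of $\C$ onto $\R^2$, then $\im(e^{i\theta}X')\ge0$ on $\C$ for some $\theta$.
\end{lem}

\begin{proof}
Write $X'=e^{\rho-i\beta}$ with $\rho,\beta$ smooth and real. We must show that the oscillation of $\beta$ is at most $\pi$.

Fix $a=a_1+ia_2\in\C$ and put $z=a+y^2/2$, where $y=y_1+iy_2$. The map
$$G_a(y)=(e^{a_1/2}E(y_2),-e^{-a_1/2}E(y_1))$$
is bounded and conformal over $a+y^2/2$. By Lemma \ref{Count}, for real $\lambda$ the map $X(a+y^2/2)+\lambda G_a(y)$ is a branched covering of degree two from the plane to the plane. By the Riemann-Hurwitz formula it has exactly one critical point. Critical points are the solutions of $yX'(z)=i\lambda e^{-|y|^2/4}$. Squaring, we see that for each $a\in\C$ and $\Lambda>0$ the equation
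\begin{equation}\label{OneSol}
(a-z)\,e^{|a-z|}X'(z)^2=\Lambda
\end{equation}
has at most one solution $z$.

For large $L$, define $r_L(z)>0$ by $r_L+\log r_L+2\rho=L+\log L$, and let $a_L(z)=z+r_Le^{2i\beta}$. Then $z$ solves (\ref{OneSol}) with $a=a_L(z)$ and $\Lambda=Le^L$. So $a_L$ is injective. As $L\to\infty$ we have $r_L=L-2\rho+o(1)$, and therefore
$$(\arg a_L,\ |a_L|-L)\to\Psi:=(2\beta,\kappa)\in(\R/2\pi\mathbb Z)\times\R,\qquad \kappa:=z\cdot e^{2i\beta}-2\rho,$$
locally uniformly.

Let $\nabla^\perp=(-\partial_t,\partial_s)$. The second equation in (\ref{Dirac}) says that $2\nabla\rho=e^{2i\beta}+2\nabla^\perp\beta$. Hence
$$\nabla\kappa=2(z\cdot ie^{2i\beta})\nabla\beta-2\nabla^\perp\beta,\qquad |\det D\Psi|=4|\nabla\beta|^2 .$$
So $\Psi$ is a local diffeomorphism on $\{\nabla\beta\ne0\}$. As a locally uniform limit of injective maps, it is injective on this set. In particular $\int_{\{|\kappa|\le n\}}|\nabla\beta|^2\le\pi n$.

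The function $f=1/((2+|z|)\log(2+|z|))$ belongs to $L^2(\C)$, and its integral along any curve tending to infinity diverges. By the coarea formula,
$$\int_\R\int_{\{\beta=b,\ |\kappa|\le n\}}f\,d\mathcal H^1\,db=\int_{\{|\kappa|\le n\}}f\,|\nabla\beta|<\infty .$$
Thus almost every $b$ is a regular value of $\beta$ such that $\kappa$ is unbounded on every curve in $\{\beta=b\}$ that tends to infinity. Moreover $\kappa$ is strictly monotone along regular level curves of $\beta$, so these curves are not closed. For almost every $b$, then, $\kappa$ maps each component of $\{\beta=b\}$ onto $\R$.

If the oscillation of $\beta$ exceeded $\pi$, we could find two such values $b$ and $b+\pi$ in the range of $\beta$. This contradicts the injectivity of $\Psi$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Class} in degree one:}]
Apply (\ref{Widder}) to $e^{-\tau/8}W$, where $W\geq0$ solves $\Delta W=\frac14W$. By uniqueness, the measure lies on $|y|=1/2$. So $W=\int\varphi_\alpha\,d\nu$ for a unique measure $\nu$ on any given half-open half circle.

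\smallskip
{\bf Representation:} Let $X$ and $\theta$ be as in Lemma \ref{HalfPlane}, with $X(0)=0$. Then
$$W:=\im(e^{i\theta}X')=\int_{[\theta-\pi,\theta)}\varphi_\alpha\,d\nu(\alpha).$$
The integrand in (\ref{Rep1}) extends smoothly to $[\theta-\pi,\theta]$, and it is a solution with $W=\varphi_\alpha$. So the difference $Y$ between $X$ and that integral satisfies $dY=c\,dP_\theta$ for a real function $c$. Since $dc\wedge dP_\theta=0$, this function is constant. Thus $X$ has the form (\ref{Rep1}).

Now let $X$ be any map of the form (\ref{Rep1}). We attach to it a finite positive measure $m$ on $[\theta-\pi,\theta]$. In the \emph{infinite case} $\int d\nu/\sin(\theta-\alpha)=\infty$, let $m=\nu+\delta_\theta+\delta_{\theta-\pi}$. In the remaining \emph{finite case} we have $X=c'P_\theta+\int P_\alpha\,d\nu/\sin(\theta-\alpha)$ for some $c'$. That is,
$$X=\int P_\alpha\,dm,\qquad m=\frac{\nu}{\sin(\theta-\alpha)}+c'_+\delta_\theta+c'_-\delta_{\theta-\pi}.$$
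The two cases correspond to (C) and (B).

\smallskip
{\bf Uniqueness:} Suppose that $X$ also equals $\int P_\alpha\,d\hat m$, with $\hat m\ge0$ finite and concentrated on some half-open half circle. Using $P_{\alpha+\pi}=-P_\alpha$, write this as an integral against a signed measure $\tilde m$ on $[\theta-\pi,\theta)$. Uniqueness for the Laplace transform gives $\nu=\sin(\theta-\alpha)\tilde m$. So we are in the finite case, and $m=\hat m$ by uniqueness of the Jordan decomposition.

In the infinite case $\theta$ is unique, and hence so are $\nu$ and $c$. Indeed, a second angle cannot be $\theta+\pi$, since $\nu\ne0$. Any other angle would give $X'=\int\varphi_\alpha\,d\mu$ for a finite complex measure $\mu$ on $[\theta-\pi,\theta)$. By (\ref{Dirac}) the measure $e^{i\alpha}\mu$ is real. Then $\nu=\sin(\theta-\alpha)e^{i\alpha}\mu$, which is the finite case.

\smallskip
It remains to prove that $X$ is a diffeomorphism onto $\R^2$ if and only if $m$ reaches at least three quadrants. Both properties fail when $\nu=0$, so let $\nu\ne0$. Lemma \ref{Monotone} applies with $G=P_\theta$, because $\im(\overline{G'}X')=\varphi_\theta W>0$.

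The symmetries of the square act on $x$ and on $e^{i\alpha}$ in the same way, so we may assume that $0\le\theta<\pi/2$. For $\theta>0$, the domain $\Omega=G(\C)$ is the quadrant with vertex $g_0=-(1/\cos\theta,1/\sin\theta)$ that contains $0$. For $\theta=0$, we have $G=(e^s-1,t)$ and $\Omega=\{g_1>-1\}$. Let $Q$ be the fourth quadrant, $-\pi/2\le\alpha\le0$. Since $m$ lives on $[\theta-\pi,\theta]$, it reaches three quadrants if and only if
\begin{enumerate}
\item[(i)] $m$ reaches all four coordinate half-planes, and
\item[(ii)] $\theta=0$, or $\nu$ reaches $Q$.
\end{enumerate}

\smallskip
{\bf Condition (i):} We claim that (i) holds if and only if $X_1$ and $X_2$ are both unbounded above and below. By symmetry it suffices to show, for arbitrary $\theta$, that $X_1$ is bounded below exactly when $m$ does not reach the left half-plane.

If $m$ does not reach it, then we are in the finite case and $X_1\ge-\int dm/\cos\alpha>-\infty$. Conversely, let $X_1\ge-C$. By (\ref{Dirac}), $e^{-s/2}(X_1+C)$ is a non-negative solution of $\Delta W=\frac14W$. Hence $X_1+C=\int_{[-\pi/2,\pi/2)}e^{\xi\cos\alpha}\,d\mu$ for a finite measure $\mu\ge0$. Since $X_1$ determines $X$, we get $X=\int P_\alpha\cos\alpha\,d\mu$. By uniqueness $m=\cos\alpha\,\mu$, and this measure does not reach the left half-plane.

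\smallskip
{\bf Condition (ii):} Let $\theta>0$. The map $G$ sends each line $s=\text{const}$ to the ray from $g_0$ with direction $e_s=(e^{s/2}/\cos\theta,\ e^{-s/2}/\sin\theta)$. By (\ref{Wedge}),
\begin{equation}\label{Vertical}
\partial_t(e_s\wedge X)=\frac{2}{\sin2\theta}\int e^{(s\cos2\alpha+t\sin2\alpha)/2}\,d\nu(\alpha).
\end{equation}
The segment from $0$ to $g_0$ is $\{s=0,\ t\le0\}$. So $g_0\wedge X$ is bounded on it if and only if $\int d\nu/(\sin2\alpha)_+<\infty$. On $[\theta-\pi,\theta]$ the function $(\sin2\alpha)_+$ is comparable to $\dist(e^{i\alpha},Q)$. Thus $g_0\wedge X$ is bounded on the segment exactly when (ii) fails. By Lemma \ref{Monotone}(c) and the previous step, (i) and (ii) are both necessary.

\smallskip
{\bf Sufficiency:} Assume (i) and (ii). We exclude each possibility in Lemma \ref{Monotone}(b). We have just excluded the vertex $g^*=g_0$, and directions $e$ parallel to an axis.

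Suppose that $g^*$ lies inside the side $g_1=-1/\cos\theta$. Approach it along $z=z_0-re^{i\theta}$ as $r\to\infty$. Then $e\wedge X=-X_2$, and
$$-\frac{dX_2}{dr}=e^{-s/2}W\ge C^{-1}\int e^{-r\sin\alpha\sin(\theta-\alpha)}\,d\nu(\alpha).$$
If this is integrable in $r$, then $\int d\nu/(\sin\alpha)_+<\infty$. For $\theta=0$ this gives $\nu=0$, and for $\theta>0$ it contradicts (ii). When $\theta>0$ there is a second side, which we approach along $z=z_0-ire^{i\theta}$. There $e\wedge X=X_1$ has derivative $e^{s/2}W$. In the same way we get $\int d\nu/(-\cos\alpha)_+<\infty$, which contradicts (ii).

Finally, suppose that $e\wedge X$ is bounded above on $\Omega$, where $e$ is a positive multiple of $(1,a)$ and $a\ne0$. If $\theta>0$ then $a>0$, and we let $t\to\infty$ in (\ref{Vertical}) on the line where $e_s$ is parallel to $e$. If $\theta=0$, we may assume that $a>0$ by reflecting $x_1$. Then (\ref{Wedge}) on the curve $t=a(e^s-1)$, $t\ge0$, gives
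$$\frac{d}{dt}(X_2-aX_1)\ge a\,e^{s/2}W\ge a\int e^{t\sin(2\alpha)/2}\,d\nu(\alpha).$$
In both cases we obtain $\int d\nu/(-\sin2\alpha)_+<\infty$. So $\nu$ is concentrated on $(-\pi/2,0)$, we are in the finite case, and the part of $m$ on this arc does not reach the left half-plane. By (i), $c'<0$. If $\theta>0$, then $m$ does not reach the upper half-plane, contrary to (i). If $\theta=0$, then $X_2(s,0)\ge0$ for $s\ge0$, and $X_1(s,0)=c'e^s+o(e^s)$ as $s\to\infty$ by dominated convergence. So $X_2-aX_1$ is not bounded above, a contradiction. Hence $X$ is onto.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Liouville Theorem}\label{LiouvilleSection}

\begin{proof}[{\bf Proof of Theorem \ref{Liouville}:}]
Let $u$ be non-quadratic, and view $H=q+ip$ as a function of $x$. We claim that, after reflections in the axes,
\begin{equation}\label{Cone}
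|H|\ge(2-o(1))\log|x|\quad\text{and}\quad p\ge-C
\end{equation}
as $x\to\infty$ in any closed subcone of the open first quadrant. The claim is unaffected by translations and by (\ref{Inv}), so in proving it we may use Theorem \ref{Class}.

The formulas for $K_\alpha'$ and $P_\alpha'$ give $|X'|\le C(1+|z|)e^{|H|/2}$ in all cases. By (\ref{System}) we have $|\nabla X_1|=e^{q/2}|X'|$ and $|\nabla X_2|=e^{-q/2}|X'|$. The functions $|H|\pm q$ are non-decreasing along rays from $z=0$. Integrating along these rays we get
$$|x_1x_2|\le C(1+|H|)^4e^{|H|},$$
which gives the first inequality in (\ref{Cone}) in every quadrant.

For the second we use Lemma \ref{Monotone}(a). In degree two, let $\hat x=X(r+ir)$ with $r$ large and fixed. Then
$$(E(s)-E(r))(x_1-\hat x_1)+(E(t)-E(r))(x_2-\hat x_2)\ge0 .$$
Since $E<\ell$ and $\ell-E(r)$ is small, this forces $s,t>0$ for large $x$ in the cone. Hence $p=st>0$.

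In degree one, take $0\le\theta<\pi/2$ and $G=P_\theta$, and let $x$ lie in a closed subcone of the open fourth quadrant. The inequality $G\wedge x\ge0$ reads $G_1|x_2|+G_2x_1\le0$. As $G_1$ is bounded below, $G_2$ is bounded above. If $\theta>0$, then $G_1$ is bounded above for the same reason. With $\xi+i\eta=e^{-i\theta}z$, it follows that $p=t=\xi\sin\theta+\eta\cos\theta\le C$. Reflecting $x_2$ changes the sign of $p$, and the claim is proved.

Now suppose that $\sup_{B_R}u\le\kappa R^2\log R$ along a sequence $R\to\infty$. The functions $v_R(x)=u(Rx)/(R^2\log R)$ are convex in each variable, are at most $\kappa$ in $B_1$, and tend to zero at the origin. So they are locally uniformly bounded and Lipschitz in $B_1$, and $\Delta v_R$ is locally bounded in $L^1$. A subsequence converges locally uniformly to some $v\le\kappa$.

Since $e^{|q|}\le\Delta u$, Jensen's inequality shows that the average of $|q(Rx)|$ over any ball $B\subset\subset B_1$ is at most $\log\log R+C$. By (\ref{Cone}),
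$$u_{12}(Rx)\ge(2-o(1))\log R-|q(Rx)|$$
on compact subsets of the open first quadrant. Hence $v_{12}\ge2$ in the sense of distributions in $B_1\cap\{x_1,x_2>0\}$. Also $v(0)=0$, and $v\ge0$ on the axes because $u$ is convex along them. Therefore $v\ge2x_1x_2$ in this region, and $\kappa\ge1$.

The function $f$ in (\ref{MSsol}) satisfies $(f')^2=2\log f$, so $f(r)\sim r\sqrt{2\log r}$ as $r\to\infty$. It follows that $\sup_{B_R}f(x_1)f(x_2)\sim R^2\log R$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Open Problems}

The following questions are left open.

\begin{enumerate}
\item Does Corollary \ref{Jorgens} hold for viscosity solutions? We use smoothness of $u$, and for a general equation that degenerates at infinity this is an assumption.
\item Which elliptic equations that force semiconvexity in exactly two or three directions have non-quadratic entire solutions?
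\item What is the slowest growth of a smooth non-quadratic entire solution of $u_{11}\cdots u_{nn}=1$ with $u_{ii}>0$, when $n\ge3$?
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
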